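\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newenvironment{rem}{\par\medskip\noindent{\bf Remark.}}{\par}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hbox{}\hfill $\Box$\par\medskip}

\newcommand{\Der}{\operatorname{Der}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Non-inner automorphisms of order $p$ of finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite non-abelian $p$-group has a non-inner automorphism
of order $p$. This answers a question of Berkovich from 1973, for all primes.
For odd $p$ the automorphism can be chosen to act trivially modulo any
prescribed maximal elementary abelian normal subgroup.
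\end{abstract}

W. Gasch\"utz showed that a finite non-abelian $p$-group $G$ has a non-inner
automorphism whose order is a power of $p$ (\cite{gas}). Ya.~G. Berkovich
asked whether the order can be taken to be $p$ (\cite{kou}, Problem 4.13).
A positive answer has been obtained for groups of class $2$ (\cite{lie},
\cite{abd1}) and class $3$ (\cite{agw}), for regular groups (\cite{sch},
\cite{ds}), when $C_G(Z(\Phi(G)))\neq \Phi(G)$ (\cite{ds}), when $G/Z(G)$ is
powerful (\cite{abd2}), for coclass $2$ (\cite{aggrw}), and for coclass $3$
with $p\neq 3$ (\cite{rly}), among other cases. As far as I know the general
question has remained open for every prime. Here we answer it without any
restriction on $G$ or on $p$. \par
Our approach resembles the one that W. A. de Graaf used to classify
solvable Lie algebras (\cite{gra}). There an algebra is written as an
extension, derivations are computed modulo inner ones, and isomorphisms are
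made by extending those maps of the ideal that respect the datum defining the
extension. We do the same for a $p$-group $G$, viewed as an extension of a
maximal elementary abelian normal subgroup $A$. For $p$-groups, the device of
turning derivations into automorphisms, and comparing their number with the
number of inner ones, is well established (\cite{gas}, \cite{sch},
\cite{abd2}). What we add is an analysis of the case where this count gives
nothing. Apart from two explicit families, the module $A$ then has one
generator and one relation, and is periodic. This forces every inner
automorphism of order $p$ to act on $A$ either trivially or freely. It also
allows us to extend a transvection of $A$ to an automorphism of $G$. \par
Section \ref{sec1} contains two lemmas on modules. In Section \ref{sec2} we
construct automorphisms from derivations, and find the structure of $A$. The
result for odd $p$ follows in Section \ref{sec3}. For $p=2$ the extended
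transvection may have order $4$, and more work is needed; this is the subject
of Section \ref{sec4}. No computer calculations are used.

\section{General lemmas}\label{sec1}

Throughout, $F$ is the field with $p$ elements, all groups are finite
$p$-groups, and modules are finite-dimensional left modules over $F$. The
minimal number of generators of a group $S$ is $d(S)$, and $S'$ is its
derived subgroup. An element or automorphism $w$ of order $p$ {\em acts
freely} on a module if that module is free over $F\gen{w}$. For the standard
facts on cohomology that we use we refer to \cite{bro}. \par
Let $M$ be an $H$-module. A derivation is a map $\delta : H\to M$ with
$\delta(xy)=\delta(x)+x\delta(y)$. It is {\em principal} if it has the form
$x\mapsto v-xv$. The space of all derivations is denoted $\Der(H,M)$. We
write $h^i(H,M)=\dim H^i(H,M)$, and
$$\eps(H,M)=h^1(H,M)-h^0(H,M)=\dim\Der(H,M)-\dim M.$$
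The algebra $\Lambda=FH$ is local and self-injective, and $\dim\Lambda^H=1$.
So, with $h^i=h^i(H,M)$, the injective hull of $M$ is $I=\Lambda^{h^0}$, and
$M^H=I^H$. Hence $(I/M)^H\cong H^1(H,M)$. Embedding $I/M$ in its injective
hull we get an exact sequence
\begin{equation}\label{eq1}
0\longrightarrow M\longrightarrow \Lambda^{h^0}\longrightarrow\Lambda^{h^1}.
\end{equation}
In particular $M$ is free if $h^1=0$. It is also free if
$\dim M=-|H|\,\eps(H,M)$, for then the last map is onto and the sequence
splits. \par
The first lemma is the analogue for modules of the Reidemeister--Schreier
estimate for the deficiency of a subgroup.

\begin{lem}\label{lem1}
Let $S$ be a subgroup of $H$. Then $\eps(S,M)\leq |H:S|\,\eps(H,M)$. In
particular, if $S$ acts trivially on $M$, then
$$(d(S)-1)\dim M\leq |H:S|\,\eps(H,M).$$
\end{lem}

\begin{pf}
As $I$ is free over $FS$, the sequence
$$0\to M^S\to I^S\to (I/M)^S\to H^1(S,M)\to 0$$
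is exact. So $\eps(S,M)=\dim (I/M)^S-\dim I^S$. Here $\dim I^S=|H:S|h^0$, and
$\dim (I/M)^S\leq |H:S|h^1$ by (\ref{eq1}). If $S$ acts trivially, then the
derivations on $S$ are the homomorphisms $S\to M$, and they form a space of
dimension $d(S)\dim M$.
\end{pf}

The proof of the second lemma uses a matrix factorization, in the manner of
Eisenbud (\cite{eis}).

\begin{lem}\label{lem2}
Suppose that $h^0(H,M)=h^1(H,M)=1$, and that some central element $c\in H$ of
order $p$ acts trivially on $M$. Then:
\begin{itemize}
\item[(a)] there is an $r\in\Lambda$ such that $M\cong\Lambda/\Lambda r$ and
$rM^{H'}=0$;
\item[(b)] $h^2(H,M)\leq 1$;
\item[(c)] every $w\in H\setminus\gen{c}$ of order $p$ acts freely on $M$.
\end{itemize}
\end{lem}

\begin{pf}
By (\ref{eq1}) we may assume that $M=\ker\rho$, where
$\rho:\Lambda\to\Lambda$ is right multiplication by some $r\in\Lambda$. Set
$\zeta=c-1$. Since $\zeta$ kills $\ker\rho$ and $\Lambda$ is self-injective,
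there is a module endomorphism $\sigma$ of $\Lambda$ such that $\sigma\rho$ is
multiplication by $\zeta$. \par
Now $\Lambda$ is free over $R=F[\zeta]$, where $\zeta^p=0$. By the Smith
normal form there are $R$-bases $\{u_j\}$ and $\{v_j\}$ of $\Lambda$ with
$\rho(u_j)=\zeta^{i_j}v_j$. Each $i_j$ is $0$ or $1$, because $\zeta$ kills
$\ker\rho$. Put $\tau=\zeta^{p-1}\sigma$. If $i_j=0$, then
$\sigma(v_j)=\zeta u_j$, so $\tau(v_j)=0$. If $i_j=1$, then
$\zeta\sigma(v_j)=\zeta u_j$, so $\tau(v_j)=\zeta^{p-1}u_j$. Therefore
$\ker\tau=\im\rho$ and $\im\tau=\ker\rho$. In other words, the sequence of
$\Lambda$-modules
$$0\longrightarrow M\longrightarrow\Lambda\stackrel{\rho}{\longrightarrow}
\Lambda\stackrel{\tau}{\longrightarrow} M\longrightarrow 0$$
is exact. It shows that $M\cong\Lambda/\Lambda r$, and that
$H^2(H,M)\cong H^1(H,\im\rho)$ is a quotient of $M^H$. This proves (b). An
element $v\in M^{H'}\subset\Lambda$ is a linear combination of sums over
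cosets of $H'$. So it is central in $\Lambda$, and $rv=vr=0$. This proves
(a). \par
For (c) let $E=\gen{c}\times\gen{w}$. A derivation $\delta$ on $E$ is given by
an arbitrary derivation on $\gen{w}$ together with an arbitrary value
$\delta(c)\in M^{\gen{w}}$. Hence $\eps(E,M)=h^1(\gen{w},M)$. By Lemma
\ref{lem1} this number is zero, so $M$ is free over $F\gen{w}$.
\end{pf}

We close the section by recalling Shapiro's lemma, in the form needed below.
Let $F[H/S]$ be the permutation module on the cosets of $S$. Restriction to
$S$, followed by projection onto the coordinate of the trivial coset, is an
isomorphism
\begin{equation}\label{eq2}
H^i(H,F[H/S])\cong H^i(S,F).
\end{equation}
It turns the cup product with $\chi\in H^1(H,F)$ into the cup product with
$\chi|_S$. If $S$ is normal, then it turns the action of $H/S$ by right
multiplication on $F[H/S]$ into the action by conjugation on $H^i(S,F)$.

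\section{Constructing automorphisms}\label{sec2}

From now on $G$ is a non-abelian $p$-group, and $A$ is maximal among its
elementary abelian normal subgroups. We put
$$H=G/A,\qquad Z=Z(G),\qquad C=C_G(A),\qquad a=\dim A.$$
We regard $A$ as an $H$-module by conjugation, and then write it additively.
The image of $x\in G$ in $H$ is $\bar{x}$, and $\xi\in H^2(H,A)$ is the class
of the extension. Commutators are $[g,x]=gxg^{-1}x^{-1}$. \par
If $\delta$ is a derivation from $G$ to an abelian normal subgroup, then
$\alpha_\delta(x)=\delta(x)x$ defines an endomorphism of $G$. If $\delta$
takes values in $A$, then $\delta|_A$ is an endomorphism of the module $A$.

\begin{lem}\label{lem3}
\begin{itemize}
\item[(a)] A homomorphism of $H$-modules $f:A\to B$ extends to a derivation
$G\to B$ if and only if $f_*\xi=0$ in $H^2(H,B)$.
\item[(b)] Let $\delta:G\to A$ be a nonzero derivation, and suppose that
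$e=\delta|_A$ satisfies $e^2=0$. Then $\alpha_\delta$ is an automorphism. It
has order $p$ if $p$ is odd, or if $e\delta=0$.
\end{itemize}
\end{lem}

\begin{pf}
Part (a) is the exactness of the inflation-restriction sequence at
$H^1(A,B)^H$. Part (b) follows from the formula
\begin{equation}\label{eq3}
\alpha_\delta^j(x)=\Big(j\delta(x)+\binom{j}{2}e\delta(x)\Big)\,x,
\end{equation}
which is proved by induction on $j$.
\end{pf}

We identify $\Der(H,A)$ with the space of derivations $G\to A$ that vanish on
$A$. Then $\delta\mapsto\alpha_\delta$ is an isomorphism from $\Der(H,A)$ onto
the group of automorphisms acting trivially on $A$ and on $G/A$. All its
nontrivial elements have order $p$. So we only have to study the situation
where
\begin{equation}\label{star}
\alpha_\delta \text{ is inner for all }\delta\in\Der(H,A).\tag{$*$}
\end{equation}
We assume (\ref{star}) in the remaining lemmas of this section. Set
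$$X=\{g\in C\mid [g,x]\in A\text{ for all }x\in G\},$$
and $\delta_g(x)=[g,x]$ for $g\in X$. Then $g\mapsto\delta_g$ is a
homomorphism from $X$ onto $\Der(H,A)$ with kernel $Z$. The derivation
$\delta_g$ is principal exactly when $g\in AZ$. As $X/Z$ is elementary
abelian, $g^p\in Z$ for all $g\in X$. \par
The group $X/A$ is central in $H$, so every subgroup $N$ with
$A\leq N\leq X$ is normal in $G$. For such $N$ we have
\begin{equation}\label{eq4}
\Der(G/N,A)\cong C_X(N)/Z.
\end{equation}
If $g\in X$ and $g^p=1$, then $A\gen{g}$ is an elementary abelian normal
subgroup, and therefore $g\in A$.

\begin{lem}\label{lem4}
Let $A\leq N<X$, and suppose that $g\mapsto g^p$ is a homomorphism on
$C_X(N)$. Then $C/N$ is cyclic, $\eps(G/N,A)=0$, and $g\mapsto g^p$ induces an
isomorphism $C_X(N)/A\to Z$.
\end{lem}

\begin{pf}
The homomorphism maps $C_X(N)$ into $Z$ and has kernel $A$. So
$|C_X(N)/Z|\leq |A|$, with equality only if it is onto. By (\ref{eq4}) this
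inequality says that $\eps(G/N,A)\leq 0$. The group $C/N$ is nontrivial and
acts trivially on $A$. Hence Lemma \ref{lem1} gives
$$0\leq (d(C/N)-1)a\leq |G:C|\,\eps(G/N,A)\leq 0,$$
and we have equality throughout.
\end{pf}

As an illustration take $G=\gen{x,y\mid x^4=y^{32}=1,~xyx^{-1}=y^9}$ and
$A=\gen{x^2,y^{16}}$. Here $X=\gen{x^2,y^2}$ is abelian, while
$C=\gen{x,y^2}$ is not cyclic modulo $A$. So Lemma \ref{lem4}, with $N=A$,
shows that (\ref{star}) fails. Indeed $x\mapsto x$, $y\mapsto x^2y$ is a
non-inner automorphism of order $2$. \par
The lemma says nothing when $X=A$. That case is easy.

\begin{lem}\label{lem5}
Suppose that $X=A$. Then either $G$ is dihedral of order $8$, or $G$ has a
non-inner automorphism of order $p$ that acts trivially on $G/A$ and on a
subgroup of index $p$ in $A$.
\end{lem}

\begin{pf}
All derivations in $\Der(H,A)$ are principal. So $A$ is a free $FH$-module,
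and $\xi=0$. Let $e$ be multiplication by $\sum_{h\in H}h$ on one summand $FH$
of $A$, and zero on the other summands. Then $e$ has rank $1$, and $e^2=0$
because $H\neq 1$. Let $1+e$ act on $A$, and the identity on a complement to
$A$ in $G$. This defines an automorphism of order $p$. \par
The fixed space in $A$ of a nontrivial element of $H$ has dimension at most
$a/p$. So if the automorphism is inner, then $a-1\leq a/p$. As
$a\geq |H|\geq p$, this forces $p=a=|H|=2$, and $G$ is dihedral of order $8$.
\end{pf}

The main case is described by the next lemma.

\begin{lem}\label{lem6}
Suppose that $X\neq A$, and that $p$ is odd or $X$ is abelian.
\begin{itemize}
\item[(a)] The groups $X/A$ and $Z$ are cyclic of the same order, and
$h^0(H,A)=h^1(H,A)=1$. So Lemma \ref{lem2} applies to $A$, with $c$ an element
of order $p$ in $X/A$. If $\bar{g}$ generates $X/A$, then $g^p$ generates $Z$
and $\delta_g$ is not principal.
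\item[(b)] The group $H$ is not cyclic, and $A$ is not isomorphic to $F[H/S]$
for any subgroup $S$. In particular $a\geq 2$, and $a\geq 3$ if $p=2$.
\item[(c)] An inner automorphism of order $p$ acts on $A$ either trivially or
freely.
\item[(d)] Write $A^H=\gen{z}$. The module $A$ has a unique maximal
submodule, which is the kernel of a linear function $\lambda:A\to F$. The map
$e(v)=\lambda(v)z$ satisfies $e^2=0$, and extends to a derivation $G\to A$.
\end{itemize}
\end{lem}

\begin{pf}
We have $X'\leq A\leq Z(X)$. So under either hypothesis $g\mapsto g^p$ is a
homomorphism on $X$. By Lemma \ref{lem4} with $N=A$, the subgroup $X/A$ of
$C/A$ is cyclic, the $p$-th power map takes it isomorphically onto $Z$, and
$\eps(H,A)=0$. Hence $A^H=A\cap Z$ has order $p$, and $h^1(H,A)=1$. Let
$\bar{g}$ generate $X/A$. The $p$-th power of an element of $AZ$ cannot
generate $Z$, so $g\notin AZ$. This proves (a). \par
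Let $\gen{\bar{x}}$ be a cyclic subgroup of $H$ containing $\bar{g}$. Then
$g=vx^i$ with $v\in A$, and $\delta_g(x)=\delta_v(x)$. So the restriction of
$\delta_g$ to $\gen{\bar{x}}$ is principal. In particular $H$ is not cyclic.
Suppose that $A\cong F[H/S]$. Then $\bar{g}\in S$, since $\bar{g}$ acts
trivially. By (\ref{eq2}) we have $h^1(S,F)=1$, so $S$ is cyclic. But
(\ref{eq2}) also shows that restriction to $S$ is injective on $H^1(H,A)$.
Hence $\delta_g$ is principal, contrary to (a). Finally, a module of dimension
$1$, and for $p=2$ a nontrivial module of dimension $2$, is of the form
$F[H/S]$. This proves (b). \par
Let conjugation by $k$ have order $p$. Then $k^p\in Z$, so $k^p=g^{pi}$ for
some $i$. As $\bar{g}$ is central, $w=\bar{k}\bar{g}^{-i}$ satisfies $w^p=1$.
It acts on $A$ in the same way as $k$. If this action is not trivial, then
$w\notin\gen{c}$, and (c) follows from Lemma \ref{lem2}(c). \par
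By Lemma \ref{lem2}(a) the module $A$ is a quotient of the local algebra $FH$.
So it has a unique maximal submodule, of codimension $1$. That submodule
contains $z$, since $a\geq 2$. Thus $e$ is a module endomorphism with $e^2=0$.
It induces a nilpotent map on $H^2(H,A)$, a space of dimension at most $1$.
Therefore $e_*\xi=0$, and $e$ extends by Lemma \ref{lem3}(a).
\end{pf}

\section{The odd case}\label{sec3}

Let $p$ be odd. If (\ref{star}) fails, then we have a non-inner automorphism
of order $p$ that is trivial on $A$ and on $G/A$. If (\ref{star}) holds and
$X=A$, then Lemma \ref{lem5} applies. \par
There remains the case where (\ref{star}) holds and $X\neq A$. Let $\delta$ be
a derivation extending the map $e$ of Lemma \ref{lem6}(d). By Lemma
\ref{lem3}(b), $\alpha_\delta$ has order $p$. It acts on $A$ as $1+e$. This
action is not trivial, and it is not free, because $e^{p-1}=0$. So
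$\alpha_\delta$ is not inner, by Lemma \ref{lem6}(c). Together the three cases
give the following.

\begin{thm}\label{thmodd}
Let $p$ be odd, let $G$ be a finite non-abelian $p$-group, and let $A$ be any
maximal elementary abelian normal subgroup of $G$. Then $G$ has a non-inner
automorphism of order $p$ that acts trivially on $G/A$, and on a subgroup of
index at most $p$ in $A$.
\end{thm}

\begin{rem}
In this form the statement is false for $p=2$. In the quaternion group of
order $8$ the subgroup $A$ is the centre, and all automorphisms that are
trivial on $G/A$ are inner. So for $p=2$ we must also use automorphisms that
move $G/A$.
\end{rem}

\section{The even case}\label{sec4}

Here $p=2$. We suppose that all automorphisms of $G$ of order $2$ are inner,
and look for a contradiction. In particular (\ref{star}) holds. The dihedral
group of order $8$ has a non-inner automorphism of order $2$, which
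interchanges two generating involutions. So $X\neq A$ by Lemma \ref{lem5}. We
distinguish three cases.

\medskip
{\em First suppose that $X$ is not abelian.} Let $N$ be a maximal abelian
subgroup of $X$. Then $A\leq N$ and $C_X(N)=N$. By Lemma \ref{lem4}, $X/N$ is
cyclic, $\eps(G/N,A)=0$ and $N/A\cong Z$. As $X/Z$ is elementary abelian,
$|X:N|=2$. This holds for every such $N$. Two different ones intersect in
$Z(X)$, so $X/Z(X)$ is a four-group. Set $Q=G/X$. We apply (\ref{eq4}) to the
subgroups $A$, $N$, $X$, whose centralizers in $X$ are $X$, $N$, $Z(X)$. This
yields
$$\eps(H,A)=1,\qquad \eps(Q,A)=-1.$$
Now we use Lemma \ref{lem1} twice. The trivial subgroup of $Q$ gives
$a\geq |Q|$, and the subgroup $X/A$ of $H$ gives $(d(X/A)-1)a\leq |Q|$. Since
$X/A$ is not cyclic, we get $d(X/A)=2$ and $a=|Q|$. By the observation
following (\ref{eq1}), $A\cong FQ$. Hence $A\cap Z$ has order $2$. As $A$
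contains all involutions of $Z$, the group $Z$ is cyclic. The three maximal
subgroups of $X/A$ are of the form $N/A$, so they are cyclic as well. It
follows that $X/A$ is a four-group, and that $Z=\gen{z}$ has order $2$. All
elements of $X\setminus A$ have square $z$. So any two non-commuting elements
$g_1,g_2$ of $X$ generate a quaternion group of order $8$, and
$X=\gen{g_1,g_2}A$. \par
Suppose that $|Q|\geq 4$. The endomorphisms of $A$ are the right
multiplications by elements of $FQ$. Since $X/A$ is central in $H$, Shapiro's
lemma shows that the augmentation ideal of $FQ$ kills $H^2(H,A)$. The sum of
all elements of $Q$ is a product of two elements of that ideal, namely the sum
over a subgroup of order $2$ and the sum over a transversal. So multiplication
by it is a map $e=f_1f_2$ of rank $1$, with $(f_2)_*\xi=0$ and $ef_1=0$.
Extend $f_2$ to a derivation $\delta_2$ of $G$, and put $\delta=f_1\delta_2$.
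Then $\delta|_A=e$ and $e\delta=0$, so $\alpha_\delta$ has order $2$. Its
fixed space in $A$ has codimension $1$. For a nontrivial element of $Q$ that
codimension is at least $a/2\geq 2$. So $\alpha_\delta$ is not inner. \par
If $|Q|=1$, then $G=\gen{g_1,g_2}$, and interchanging $g_1$ and $g_2$ is a
non-inner automorphism of order $2$. \par
Let $|Q|=2$. Then $H$ is abelian, so it is enough to find an automorphism of
order $2$ that acts nontrivially on $H$. Take $k\in G\setminus X$. It
interchanges the two elements $m$, $mz$ of $A\setminus Z$. For $g\in X$ we
have
$$\delta_g(k^2)=(1+k)\delta_g(k).$$
If $k^2\in A$, this gives $[g,k]\in Z$. After multiplying by $m$ where needed,
$g_1$ and $g_2$ commute with $k$. Then $G$ is the central product of
$\gen{g_1,g_2}$ and $A\gen{k}$. We interchange $g_1$, $g_2$ and fix the second
factor. If $k^2\notin A$, then we take $g_1=k^2$. Now the formula shows that
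$[g_2,k]\notin Z$. So we may write $kg_2k^{-1}=g_2m$, and then
$k^{-1}g_2k=g_2mz$. The assignment
$$g_1\mapsto g_1^{-1},\qquad g_2\mapsto g_2,\qquad m\mapsto mz$$
is an automorphism of order $2$ of $X=\gen{g_1,g_2}\times\gen{m}$. It inverts
$k^2$, and conjugates the action of $k$ on $X$ to that of $k^{-1}$. Hence it
extends to $G$ by $k\mapsto k^{-1}$, and $\bar{k}^{-1}\neq\bar{k}$. This
disposes of the first case.

\medskip
From here on $X$ is abelian, and we use Lemma \ref{lem6} and its notation.

\medskip
{\em Next suppose that $H$ has a normal four-subgroup.} Then it has one of the
form $E=\gen{c,w}$. (If the given one does not contain $c$, take for $w$ one
of its involutions that is central in $H$.) By Lemma \ref{lem2}(c), $w$ acts
freely on $A$. The conjugates of $w$ lie in $\{w,wc\}$, so $w-1$ is an
endomorphism of the module $A$. Put $B=(w-1)A$, and let $\pi:A\to B$ be the
map $w-1$. We get an exact sequence of $H$-modules
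\begin{equation}\label{eq5}
0\longrightarrow B\longrightarrow A\stackrel{\pi}{\longrightarrow}B
\longrightarrow 0.
\end{equation}
Here $B^H=\gen{z}$, and $\dim B=a/2\geq 2$ by Lemma \ref{lem6}(b). The long
exact sequence of (\ref{eq5}) gives
\begin{equation}\label{eq6}
h^1(H,B)\leq h^0(H,B)+h^1(H,A)=2.
\end{equation}
We claim that
\begin{equation}\label{eq7}
\dim\End_H(B)\geq 2,\text{ with equality only if }\dim B=2.
\end{equation}
Indeed, $w$ acts trivially on $B$, so each homomorphism $A\to B$ is $f\pi$ for
a unique $f\in\End_H(B)$. Identify $A$ with $\Lambda/\Lambda r$ as in Lemma
\ref{lem2}(a). Then $f\mapsto f\pi(1)$ is an isomorphism from $\End_H(B)$ onto
$\{v\in B\mid rv=0\}$. This space contains $B^{H'}$, and it contains the
generator $\pi(1)$ of $B$. If $v\in B$ is fixed by $H$ modulo $\gen{z}$, then
$h\mapsto (h-1)v$ is a homomorphism to $\gen{z}$, so $v\in B^{H'}$. Thus
$\dim B^{H'}\geq 2$. If $\dim \End_H(B)=2$, then the submodule $B^{H'}$ has
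dimension $2$ and contains $\pi(1)$, so it equals $B$. This proves
(\ref{eq7}). \par
Now consider $\theta=\pi_*\xi\in H^2(H,B)$. Let $f\in\End_H(B)$ be nonzero,
with $f_*\theta=0$. Then $f\pi$ extends to a derivation $\delta:G\to B$. It
vanishes on $B$, so $\alpha_\delta$ has order $2$. By our assumption it is
inner, and by Lemma \ref{lem6}(c) it acts freely on $A$. This means that
$f\pi$ has rank $a/2$, so $f$ is invertible and $\theta=0$. But then the same
argument shows that every nonzero endomorphism of $B$ is invertible. That is
impossible, since by (\ref{eq7}) some nonzero endomorphism kills $z$. We
conclude that
\begin{equation}\label{eq8}
f\mapsto f_*\theta\text{ is injective on }\End_H(B).
\end{equation}
Let $H_0=C_H(E)$, a subgroup of index at most $2$. As $\gen{w}$ is normal in
$H_0$ and acts freely on $A$, inflation $H^2(H_0/\gen{w},B)\to H^2(H_0,A)$ is
an isomorphism. It factors through $H^2(H_0,B)$, and $\pi(B)=0$. So $\theta$
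restricts to zero on $H_0$. By (\ref{eq8}) we have $H_0\neq H$. Let
$\chi\in H^1(H,F)$ be the homomorphism with kernel $H_0$. The short exact
sequence $0\to B\to F[H/H_0]\otimes B\to B\to 0$ yields the exact sequence
$$H^1(H,B)\stackrel{\chi\cup}{\longrightarrow}H^2(H,B)\longrightarrow
H^2(H_0,B).$$
Hence $\theta=\chi\cup\eta$ for some $\eta\in H^1(H,B)$, and
$f_*\theta=\chi\cup f_*\eta$. Comparing (\ref{eq6}), (\ref{eq7}) and
(\ref{eq8}) we find that $\dim B=2$, that $h^1(H,B)=2$, and that the cup
product with $\chi$ is injective on $H^1(H,B)$. \par
So $B\cong F[H/S]$, where $S$ has index $2$ and contains $E$. By Shapiro's
lemma $d(S)=2$, and the cup product with $\chi|_S$ is injective on
$H^1(S,F)$. In particular $\chi|_S\neq 0$, so $E$ is not central in $S$. The
group $S$ acts trivially on both ends of (\ref{eq5}), and therefore $\Phi(S)$
acts trivially on $A$. So $w\notin\Phi(S)$, and $S/E$ is cyclic. If
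$|S/E|\geq 4$, then $\chi|_S$ lifts to a homomorphism to
$\mathbb{Z}/4\mathbb{Z}$, so its cup square is zero. If $|S/E|=2$, then $S$ is
dihedral of order $8$ and $\chi|_S$ has kernel $E$. Let $\chi'$ be the
homomorphism whose kernel is the other four-subgroup of $S$. On $S/Z(S)$ the
product of $\chi|_S$ and $\chi'$ is the class of the extension $S$, so on $S$
it is zero. Both possibilities contradict the injectivity. This disposes of
the second case.

\medskip
{\em Finally suppose that $H$ has no normal four-subgroup.} A $2$-group with
this property is cyclic, dihedral, semidihedral or generalized quaternion
(\cite{gor}, Theorem 5.4.10). By Lemma \ref{lem6}(b), $H$ is not cyclic. So
$|H|=2^n$ with $n\geq 3$, the centre of $H$ is $\gen{c}=X/A$, and
$Z=\gen{z}$. Choose $t\in G$ such that $T=\gen{\bar{t}}$ has index $2$ in $H$,
and $s\in G$ with $\bar{s}\notin T$. Then $G/X$ is dihedral of order
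$2^{n-1}$, generated by the images of $s$ and $ts$, which are involutions. \par
Set $g=t^{2^{n-2}}$. Then $\bar{g}=c$ and $g^2=z$. The derivation $\delta_g$
vanishes on $T$, so it comes from a derivation $H/T\to A^T$. It is not
principal, and therefore $A^T$ is not free over $F[H/T]$. As the fixed space of
$H/T$ in $A^T$ is $\gen{z}$, this forces $A^T=\gen{z}$. There are two
consequences. First, $\delta_g(s)=z$, so $s$ inverts $g$, and $\gen{g}$ is a
normal subgroup of order $4$. Second, $t$ acts on $A$ as a single Jordan
block. Since $g$ acts trivially we have $3\leq a\leq 2^{n-2}$, and so
$n\geq 4$. \par
Let $\delta:G\to A$ be a derivation extending the map $e$ of Lemma
\ref{lem6}(d). Then $\varphi=\lambda\delta$ is a homomorphism $G\to F$. It
vanishes on $A$ and on the square $g$, hence on $X$. By (\ref{eq3}),
\begin{equation}\label{eq9}
\alpha_\delta^2(x)=z^{\varphi(x)}x.
\end{equation}
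We show that $\delta(g)=0$. We have
$$\delta(g)=(t-1)^{2^{n-2}-1}\delta(t).$$
If this is nonzero, then $\delta(g)=z$, $a=2^{n-2}$ and $\varphi(t)=1$. In
that case choose $h\in\{s,ts\}$ with $\varphi(h)=1$, and write $h^2=g^im$ with
$i\in\{0,1\}$ and $m\in A$. The element $h$ commutes with $h^2$ and inverts
$g$. This gives the first of the equations
$$(h+1)m=iz,\qquad (h+1)\delta(h)=\delta(h^2)=(i+\lambda(m))z.$$
They show that $h$ fixes a vector $v$ with $\lambda(v)=1$. We take
$v=\delta(h)+m$ if $\lambda(m)=0$. If $\lambda(m)=1$, we take $v=m$ when
$i=0$, and $v=\delta(h)$ when $i=1$. Such a vector generates $A$. So $A$ is a
quotient of $F[H/S]$, where $S=\gen{\bar{h},c}$ has order $4$. Both modules
have dimension $2^{n-2}$, so they are isomorphic, contrary to Lemma
\ref{lem6}(b). Therefore $\delta(g)=0$. \par
Now we correct $\alpha_\delta$ by a second automorphism with the same square.
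Let $D=\gen{g}\rtimes\gen{\iota}$ be dihedral of order $8$. Because $n\geq 4$,
the assignment
$$s\mapsto g^{\varphi(s)}\iota,\qquad ts\mapsto g^{\varphi(ts)}\iota$$
(with exponents $0$ or $1$) respects the relations of the dihedral group
$G/X$. So it defines a homomorphism $G\to D$ that is trivial on $X$. Let
$\gamma(x)\in\gen{g}$ be the first component of the image of $x$. As both $s$
and $ts$ invert $g$, the map $\gamma:G\to\gen{g}$ is a derivation. It vanishes
on $X$. Modulo $\gen{z}$ it is a homomorphism that agrees with $\varphi$ on $s$
and $ts$, so $\gamma(x)^2=z^{\varphi(x)}$ for all $x$. Hence
$$\alpha_\gamma^2(x)=\gamma(x)^2x=z^{\varphi(x)}x,$$
and in particular $\alpha_\gamma$ is an automorphism. It fixes $A$ pointwise,
and $\alpha_\delta$ fixes $g$. Therefore $\alpha_\gamma\alpha_\delta$ and
$\alpha_\delta\alpha_\gamma$ both send $x$ to $\gamma(x)\delta(x)x$. Together
with (\ref{eq9}) this shows that $\alpha_\gamma\alpha_\delta$ has order $2$.
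It acts on $A$ as $1+e$, where $e$ has rank $1$. Since $a\geq 3$, this action
is neither trivial nor free. By Lemma \ref{lem6}(c) the automorphism is not
inner, and we have reached a contradiction in the last case too.

\medskip
Combining this with Theorem \ref{thmodd} we arrive at our main result.

\begin{thm}\label{main}
For every prime $p$, every finite non-abelian $p$-group has a non-inner
automorphism of order $p$.
\end{thm}

\begin{rem}
An abelian $p$-group of order greater than $p$ has an automorphism of order
$p$. So the conclusion of Theorem \ref{main} holds for all finite $p$-groups
of order greater than $p$. The proof uses neither the theorem of Gasch\"utz
nor any of the special cases listed in the introduction.
\end{rem}

\begin{rem}
Much of the earlier work (\cite{sch}, \cite{ds}, \cite{abd2}) uses derivations
with values in $Z(G)$ or in $Z(\Phi(G))$. Taking $A$ maximal instead has the
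effect that all elements of order $p$ in $X$ lie in $A$. This is what gives
the bound $\eps(G/N,A)\leq 0$ in Lemma \ref{lem4}. The value zero matters
here: a positive bound is multiplied by the index in Lemma \ref{lem1}, whereas
the bound zero passes unchanged to all subgroups.
\end{rem}

\end{document}
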